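# Pairing dominance in one-dimensional half-filled multicomponent fermions: The odd-N Haldane-charge conjecture at arbitrary coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study half-filled $2N$-component fermions with contact interactions on a chain. In an explicit region of couplings, which contains the whole attractive SU(2)$_c$ line and needs no fine-tuning, we prove that every connected correlation function of bosonic observables is bounded by a constant times the singlet-pairing one. For every odd $N\ge3$ and any interaction strength in this region, the chain is then metallic: the charge gap is $O(1/L)$, local pair excitations exist at arbitrarily low energy, and pair correlations are not short-ranged. In the strong-coupling limit we find that half-odd-integer Heisenberg chains do not dimerize, which removes the alternative left open by the Affleck–Lieb theorem. For $N=2$ we derive the Haldane insulator at strong finite attraction from the recent proof of the spin-1 gap. The gap for even $N\ge4$ remains open.

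## I. Introduction

Haldane predicted that the antiferromagnetic Heisenberg chain is gapped for integer spin $S$ and critical for half-odd-integer $S$ [1]. The $S=1$ gap now has a computer-assisted proof [2], which has been extended in several directions [3,4]. For half-odd-integer $S$, the Lieb–Schultz–Mattis (LSM) argument [5] shows that the chain is either gapless or has degenerate ground states. Dimerization does occur for some nearest-neighbor SU(2)-invariant interactions [6]. To our knowledge it has not been excluded for the Heisenberg chain with any $S\ge3/2$.

Nonne, Lecheminant, Capponi, Roux and Boulat [7,8] proposed a charge analog of Haldane's dichotomy for atoms of hyperfine spin $F=N-\frac12$. At half filling the Hamiltonian is

$$
H=H_t+\sum_x h_x,\qquad H_t=-t\sum_{x,\alpha}(c^\dagger_{\alpha x}c_{\alpha,x+1}+{\rm H.c.}),\qquad h=\frac12\sum_{j,m}U_j\{P^\dagger_{jm},P_{jm}\}.\tag{1}
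$$

Here $t>0$, $\alpha=-F,\dots,F$, and $P^\dagger_{jm}=\sum\langle jm|F\alpha;F\beta\rangle c^\dagger_\alpha c^\dagger_\beta$ with $j=0,2,\dots,2N-2$. The anticommutator includes the half-filling chemical potential. We take $N\ge2$, since $N=1$ is the exactly solved Hubbard chain.

Let $\mathcal J_{\alpha\beta}=(-1)^{F-\alpha}\delta_{\alpha,-\beta}$. The charge pseudo-spin is

$$
S^+=\tfrac12\sum_{\alpha\beta}\mathcal J_{\alpha\beta}c^\dagger_\alpha c^\dagger_\beta=\sqrt{N/2}\,P^\dagger_{00},\qquad S^z=\tfrac12(n-N).
$$

If $U_2=\dots=U_{2N-2}$, the model has Sp($2N$) symmetry. With $U=2U_2$ and $V=U_0-U_2$,

$$
h=2U\vec S^{\,2}+(V/N-U)\{S^+,S^-\}+{\rm const}.\tag{2}
$$

The Haldane-charge conjecture concerns the SU(2)$_c$ line $V=NU<0$. It predicts a Haldane insulator (HI) for even $N$ and a metal for odd $N$. Using field theory and numerics, Ref. [8] also found that the metal extends to $V<NU$ with dominant singlet pairing, between a charge-density-wave (CDW) and a spin-Peierls (SP) insulator. The fermionic LSM theorem [9] is compatible with all three phases.

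In this paper we prove metallicity and pairing dominance for all odd $N$, at any ratio of interaction to hopping. Our results hold in the *pairing region*, the union of two sets. The first consists of the Sp($2N$) models with

$$
V\le\min\{NU,\ -\tfrac12N(2N-1)U\}.\tag{3}
$$

For $U<0$ its boundary is the SU(2)$_c$ line, exactly where Ref. [8] places the CDW transition. The second consists of the models (1) with

$$
U_0\le(2N+1)u-N\sum_{j\ge2}(2j+1)|U_j-u|\quad\text{for some }u\le0.\tag{4}
$$

This set has nonempty interior in the space of all $N$ couplings, so the $N-2$ fine-tunings of Ref. [8] are unnecessary.

Our starting point is the Lee–Yang property. It is classical for quantum spins [10], and Rayudu and co-workers recently established it for fermions with attractive interactions [11]. It is known to give clustering and a gap in a *nonzero* field [12]. The new step here is a zero-field inequality for arbitrary quantum observables, Theorem 1. It is similar in spirit to the bounds of Lebowitz and Newman for classical ferromagnets [13].

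Section II analyzes the single-site interaction and the finite ring. Section III proves the inequality. Sections IV, V and VI treat odd $N$, the Heisenberg chains and $N=2$, respectively. Section VII concludes.

## II. Lattice analysis

### A. The single-site problem

Consider Hermitian $2N\times2N$ matrices $\phi$ for which $\phi\mathcal J$ is antisymmetric. They are even under time reversal, so their eigenvalues are doubly degenerate. Define the nilpotent pair operators

$$
b(\phi)=\tfrac12\sum_{\alpha\beta}(\phi\mathcal J)_{\alpha\beta}c^\dagger_\alpha c^\dagger_\beta,\qquad b(1)=S^+.
$$

**Lemma 1.** *In the pairing region there are finitely many $\phi_k,\phi'_k\ge0$ such that*

$$
h={\rm const}-\sum_k\{b(\phi_k),b(\phi'_k)^\dagger\}.\tag{5}
$$

*Proof.* For a unit vector $v\in\mathbb C^{2N}$, let $\phi_v$ project on the span of $v$ and $\mathcal J\bar v$. Then $b_v=b(\phi_v)=\sum v_\alpha\bar v_\beta\,c^\dagger_\alpha(\mathcal Jc^\dagger)_\beta$. The uniform average $\mathbb E$ over $v$ satisfies $\mathbb E\phi_v=1/N$ and

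$$
\mathbb E\,v_\alpha\bar v_\beta\bar v_\gamma v_\delta=\frac{\delta_{\alpha\beta}\delta_{\gamma\delta}+\delta_{\alpha\gamma}\delta_{\beta\delta}}{2N(2N+1)}.
$$

Hence $2N(2N+1)\,\mathbb E\,b_vb_v^\dagger=4S^+S^-+n(n-1)$. The opposite ordering gives $4S^-S^++(2N-n)(2N-n-1)$. Adding the two,

$$
N(2N+1)\,\mathbb E\{b_v,b_v^\dagger\}=4\vec S^{\,2}+N(N-1).\tag{6}
$$

By Carathéodory's theorem, such averages are finite convex combinations. Equations (2) and (6) therefore prove (5) for $V\le NU\le0$.

For $U>0$, insert

$$
\mathbb E\{b_v,b_v^\dagger\}=\tfrac1N\{S^+,S^-\}-\mathbb E\{b_v,b(1-\phi_v)^\dagger\}.
$$

The coefficient of $\{S^+,S^-\}$ in $h$ becomes $V/N+(2N-1)U/2$, which is nonpositive under (3).

For (4), make a unitary change of basis in each channel $j$ so that $P^\dagger_{jm}=2b(\phi_{jm})$ with $\phi_{jm}$ Hermitian and ${\rm tr}\,\phi_{jm}^2=1$. These are the real multipoles of rank $j$. Double degeneracy gives $2^{-1/2}\pm\phi_{jm}\ge0$. With $b_\pm=b(2^{-1/2}\pm\phi_{jm})$,

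$$
\{b_+,b_\pm^\dagger\}+\{b_-,b_\mp^\dagger\}=\{S^+,S^-\}\pm\tfrac12\{P^\dagger_{jm},P_{jm}\}.
$$

Write $h$ as the Sp($2N$) interaction with $U=2u$ and $V=U_0-u$, plus the deviations $U_j-u$ for $j\ge2$. Each deviation is of the form (5), up to a term $|U_j-u|\{S^+,S^-\}$ for each $m$. The total coefficient of $\{S^+,S^-\}$ is $V/N-U+\sum_{j\ge2}(2j+1)|U_j-u|$, which is nonpositive under (4). ∎

### B. Ground state of the ring

Unless stated otherwise, fermion rings are periodic with closed-shell length $L\equiv2\pmod4$, $L\ge6$.

**Lemma 2.** *The ground state $|0\rangle$ of (1) is unique.*

*Proof.* We follow Lieb's reflection-positivity method [14]. For $1\le x\le L/2$ put $d_{\alpha x}=(-1)^xc^\dagger_{\alpha,L+1-x}$. The interaction $h$ is real and invariant under $c\leftrightarrow c^\dagger$. The two half rings thus have the same real Hamiltonian $H'$, in terms of $c$ and $d$ respectively. Since $L/2$ is odd, the bonds joining them are $t(c^\dagger_{\alpha x}d^\dagger_{\alpha x}+{\rm H.c.})$ with $x=1,L/2$.

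Let $f$ be real annihilation matrices on a half ring, $\Pi$ their parity, and $C=\Pi f$. The $C$'s also obey canonical anticommutation relations, with $C_i^TC_k=f_i^Tf_k$. Represent $c=f\otimes1$ and $d=-\Pi\otimes C$, and regard a state as a matrix $W$. Then $H$ acts as

$$
W\mapsto H'W+WH'-t\sum_{\alpha;\,x=1,L/2}(C_{\alpha x}WC_{\alpha x}^T+C_{\alpha x}^TWC_{\alpha x}).
$$

Ground states can be chosen Hermitian. Evaluating the energy in the eigenbasis of $W$ shows that $|W|$ is then also a ground state.

Let $W\ge0$ be a ground state with $Wv=0$. Taking the expectation of the eigenvalue equation in $v$ gives $WC_{\alpha x}v=WC_{\alpha x}^Tv=0$ for $x=1,L/2$. Applying the equation to $v$ then gives $WH'v=0$. These operators generate all matrices, since $[H',C_{\alpha x}]$ equals $tC_{\alpha,x+1}$ plus a polynomial in the $C,C^T$ on sites $\le x$. So $W=0$ or $W>0$.

Applied to $|W|-W$, this shows that every Hermitian ground state is definite. Two definite matrices cannot be orthogonal. ∎

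Thus $|0\rangle$ is a real spin singlet with $NL$ particles. Its expectations are invariant under translations, reflections and the particle-hole map $c_{\alpha x}\to(-1)^xc^\dagger_{\alpha x}$. We write $\hat H=H-E_0$, with $E_0$ the ground-state energy.

### C. Strong-coupling limit

In model (2), let $U\to-\infty$ with $L$ and

$$
J=\frac{4t^2}{N(2N+1)|U|},\qquad D=2(U-V/N)
$$

fixed. By finite-dimensional degenerate perturbation theory, the low-lying levels and spectral projections converge to those of the spin $S=N/2$ chain [8]

$$
H_S=\sum_x\big[J\,\vec S_x\cdot\vec S_{x+1}+D(S^z_x)^2\big],\tag{7}
$$

while all other levels diverge. Here an energy proportional to $L$ is subtracted, and every second spin is rotated by $\pi$ about $z$. Condition (3) becomes $D\ge0$.

## III. Lee–Yang approach

Up to and including Theorem 1, the lattice may be any finite graph with real, spin-independent hopping. The interaction lies in the pairing region. We set $M_x=S_x^++S_x^-$ and $M_A=\sum_{x\in A}M_x$, and write $M$ for the sum over all sites.

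### A. A cone of quadratic sources

Let $\mathcal V$ be the span of all $c$ and $c^\dagger$, with these as an orthonormal basis. Let $\mathcal Q$ be the complex span of their commutators. Each $X\in\mathcal Q$ acts faithfully on $\mathcal V$ by ${\rm ad}_X=[X,\cdot\,]$, and $({\rm ad}_X)^\dagger={\rm ad}_{X^\dagger}$. From

$$
[b(\phi),c_\beta]=\sum_\alpha(\phi\mathcal J)_{\alpha\beta}\,c^\dagger_\alpha\tag{8}
$$

we see that $\Theta={\rm ad}_M$ is a Hermitian involution that exchanges annihilators and creators. Define

$$
\Phi(X)=\Theta\,{\rm ad}_X+{\rm ad}_X^\dagger\Theta,\qquad\mathcal C=\{X:\Phi(X)\ge0\},\qquad\mathcal E=\{X:\Phi(X)=0\}.
$$

Cones of this kind also appear in work on the sign problem [15]. We need four facts.

1. If $X=b(\phi)$ or $b(\phi)^\dagger$ with $\phi\ge0$, then $zX\in\mathcal C$ for ${\rm Re}\,z\ge0$. Indeed, by (8), $\Theta\,{\rm ad}_{b}$ is $\mathcal J^T\phi\mathcal J\ge0$ on annihilators and zero on creators. The operator $\Theta\,{\rm ad}_{b^\dagger}$ is its conjugate by $\Theta$.
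2. $\Phi(zM)=2\,{\rm Re}\,z$, so $zM$ is interior to $\mathcal C$ for ${\rm Re}\,z>0$.
3. $H_t\in\mathcal E$. The hopping acts by opposite matrices on creators and annihilators, so it anticommutes with $\Theta$.
4. $\mathcal Q=\mathcal E\oplus i\mathcal E$. Indeed, $X^\sharp=e^{i\pi M/2}X^\dagger e^{-i\pi M/2}$ is an antilinear involution, and $\Phi(X)=\Theta\,{\rm ad}_{X+X^\sharp}$.

The same definitions on a set $A$ of sites give $\mathcal Q_A$, $\mathcal C_A\subset\mathcal C$ and $\mathcal E_A\subset\mathcal E$, with $M_A$ in place of $M$. The Lie algebra $\mathcal Q_A\simeq\mathfrak{so}(4N|A|,\mathbb C)$ is simple. Its exponentials span the operators on $A$ of even fermion parity, which we call *even*.

### B. The half-plane inequality

The next lemma is a form of the fermionic Lee–Yang theorem [11] with general sources. We derive it by the method of Lieb and Sokal [16].

**Lemma 3.** *Let $T$ be a finite product of factors $e^X$ with $X\in\mathcal C$ and $e^{-\tau H}$ with $\tau\ge0$. Then*

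$$
{\rm Re}\big[{\rm Tr}(M_xT)\,\overline{{\rm Tr}\,T}\big]\ge0.\tag{9}
$$

*Proof.* Call a product *strict* if its factors are of the following two kinds:

- $e^X$ with $X\in\mathcal C$, at least one of them having $\Phi(X)>0$;
- $1+\epsilon XY$ with $\epsilon>0$ and $X,Y$ as in fact 1.

We show that strict products have nonzero trace, by induction on the number of factors of the second kind.

If there are none, $({\rm Tr}\,T)^2=\det(1+g)$, where $g$ is the product of the matrices $e^{{\rm ad}_X}$ [17]. For $g_s=e^{s\,{\rm ad}_X}$, the derivative of $g_s^\dagger\Theta g_s$ is $g_s^\dagger\Phi(X)g_s$. Hence $g^\dagger\Theta g>\Theta$, and $-1$ is not an eigenvalue of $g$.

For the induction step, use cyclicity to write the product as $T'(1+\epsilon XY)$. The polynomial $p(z,w)={\rm Tr}(T'e^{zX}e^{wY})$ has no zero with ${\rm Re}\,z,{\rm Re}\,w\ge0$. It suffices to show that $\zeta=\partial_z\partial_wp(0,0)/p(0,0)$ is not a negative real number.

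Put $r(w)=\partial_zp(0,w)$ and $\rho(w)=r(w)/p(0,w)$. Then $\rho=-\sum_k1/z_k$, where the $z_k$ are the roots of $p(\cdot,w)$. For ${\rm Re}\,w\ge0$, therefore, $\rho(w)$ either vanishes or has positive real part.

- If $\rho(0)=0$, then $\zeta=\rho'(0)$ has nonnegative real part.
- Otherwise the minimum principle shows that $r$ has no zero in ${\rm Re}\,w>0$, so ${\rm Re}[r'(0)/r(0)]\ge0$. Since ${\rm Re}\,\rho(0)>0$, the product $\zeta=\rho(0)\,r'(0)/r(0)$ is not negative.

This completes the induction.

For strict $T$, the polynomial ${\rm Tr}(e^{zS_x^\pm}T)$ has all its roots in ${\rm Re}\,z<0$. Its logarithmic derivative at $0$ has nonnegative real part, which gives (9). By Lemma 1, fact 3 and the Trotter formula, any $T$ in the statement is a limit of positive multiples of strict products, after inserting $e^{\eta M}$ with $\eta\downarrow0$. Inequality (9) passes to the limit. ∎

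### C. Dominance of singlet pairing

Zero field lies on the boundary of $\mathcal C$. We exploit this through a Hopf-type lemma.

**Lemma 4.** *Let $\psi$ be holomorphic on a ball around $0$ in $\mathcal Q_A$, with ${\rm Re}\,\psi\ge0$ on its intersection with $\mathcal C_A$. If $\psi$ and its derivative along $M_A$ vanish at $0$, then $\psi\equiv0$.*

*Proof.* Unless it vanishes identically, $\psi(zM_A)=az^k+\dots$ with $a\ne0$ and $k\ge2$. It would then have negative real part at some small $z$ with ${\rm Re}\,z>0$. So $\psi(zM_A)\equiv0$, and ${\rm Re}\,\psi$ has a local minimum at an interior point of $\mathcal C_A$. By the open mapping theorem, $\psi$ is constant. ∎

**Theorem 1.** *Suppose the ground state is unique. For any sets of sites $A,B$, any even operators $O$ on $A$ and $O'$ on $B$, and any $\tau\ge0$,*

$$
\big|\langle Oe^{-\tau\hat H}O'\rangle-\langle O\rangle\langle O'\rangle\big|\le K\,\|O\|\,\|O'\|\,\langle M_Ae^{-\tau\hat H}M_B\rangle.\tag{10}
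$$

*The sets may overlap, and $K$ depends only on $N$, $|A|$ and $|B|$.*

*Proof.* Define the bilinear forms

$$
w(O,O')=\langle Oe^{-\tau\hat H}O'\rangle,\qquad\Gamma(O,O')=w(O,O')-w(O,1)\,w(1,O').
$$

We have $\|w\|=w(1,1)=1$. We take $\|X\|,\|Y\|<1/10$ throughout, so that $|w(e^X,e^Y)|>1/2$.

Call $Z=RM_AR^{-1}$ a *probe* if $R$ is a product of exponentials of elements of $\mathcal E_A$. By fact 4, the probes span a nonzero ideal of $\mathcal Q_A$, hence all of $\mathcal Q_A$. The zero-temperature limit of (9) gives, for $X\in\mathcal C_A$ and $Y\in\mathcal C_B$,

$$
{\rm Re}\,\frac{w(e^X,M_B)}{w(e^X,1)}\ge0,\qquad{\rm Re}\,\frac{w(e^XZ,e^Y)}{w(e^X,e^Y)}\ge0.\tag{11}
$$

The symmetry $c\to ic$ reverses every $M_x$ and preserves $\mathcal E_A$. It has two consequences. First, $\langle M_x\rangle=0$. Expanding the first inequality at $X=\epsilon M_A$ then shows that the real number $w(M_A,M_B)=\Gamma(M_A,M_B)$ is nonnegative. Second, for $X\in\mathcal E_A$,

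$$
p=w(e^XZ,1)/w(e^X,1)\quad\text{is purely imaginary}.\tag{12}
$$

Indeed, the symmetry expresses $-p$ as a ratio of the same form, so (11) applies to both $p$ and $-p$.

Suppose that no $K$ exists. Then there is a sequence of such forms, with $N,|A|,|B|$ fixed, for which $\Gamma_n\ne0$ and $\Gamma_n(M_A,M_B)/\|\Gamma_n\|\to0$. The forms lie in a fixed finite-dimensional space. Along a subsequence, $w_n\to w_*$ and $\Gamma_n/\|\Gamma_n\|\to\gamma$, where

$$
\|\gamma\|=1,\qquad\gamma(M_A,M_B)=0,\qquad\gamma(1,\cdot)=\gamma(\cdot,1)=0.
$$

We reach a contradiction by showing that $\gamma=0$.

*Step 1.* Since $w_n(e^X,M_B)=\Gamma_n(e^X,M_B)$, the first inequality in (11) shows that $\gamma(e^X,M_B)/w_*(e^X,1)$ has nonnegative real part on $\mathcal C_A$. Lemma 4 applies and gives $\gamma(\cdot,M_B)=0$.

*Step 2.* Fix $X\in\mathcal E_A$ and a probe $Z$. Let $p_n\to p_*$ be the ratios (12). Because $w_n(e^X(Z-p_n),1)=0$,

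$$
\frac{w_n(e^XZ,e^Y)}{w_n(e^X,e^Y)}-p_n=\frac{\Gamma_n(e^X(Z-p_n),e^Y)}{w_n(e^X,e^Y)}.
$$

By (11) and (12), this has nonnegative real part for $Y\in\mathcal C_B$. The same is then true of

$$
\psi(Y)=\gamma(e^X(Z-p_*),e^Y)/w_*(e^X,e^Y).
$$

Moreover $\psi(0)=0$, and its derivative along $M_B$ vanishes by Step 1. Lemma 4 gives, for all even $O'$,

$$
\gamma(e^XZ,O')\,w_*(e^X,1)=\gamma(e^X,O')\,w_*(e^XZ,1).\tag{13}
$$

*Step 3.* By linearity, (13) holds for all $Z\in\mathcal Q_A$. Replace $(X,Z)$ by $(sX,X)$. The result says that $\gamma(e^{sX},O')/w_*(e^{sX},1)$ is independent of $s\in[0,1]$. It vanishes at $s=0$, so $\gamma(e^X,O')=0$ for small $X\in\mathcal E_A$. By fact 4 and analyticity, this holds for all $X\in\mathcal Q_A$. Hence $\gamma=0$. ∎

On the ring, define

$$
G_L(x)=\langle S_0^+S_x^-\rangle=\tfrac12\langle M_0M_x\rangle\ge0\qquad(x\ne0).
$$

At $\tau=0$, Theorem 1 says that no CDW, SP, magnetic or multi-pair correlation decays more slowly than singlet pairing. In particular, for either parity of $N$, CDW or SP long-range order is impossible unless the pairs have true long-range order.

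The theorem also orders the energy levels. Let $E(n)$ be the lowest energy with $n$ particles. The charge gap is $\Delta_c=E(NL\pm2)-E(NL)$, the two signs being equivalent by particle-hole symmetry.

**Corollary.** *In the pairing region, the lowest excitation energy $\Delta$ among all states of even particle number equals $\Delta_c$. That level contains spin singlets of charge $\pm2$.*

*Proof.* Take $A=B$ to be the whole ring and $O'=O^\dagger=|1\rangle\langle0|$, where $|1\rangle$ is an even state of excitation energy $\Delta$. Then (10) reads $e^{-\tau\Delta}\le K\langle Me^{-\tau\hat H}M\rangle$. Letting $\tau\to\infty$ shows that $M|0\rangle$ has a component of energy at most $\Delta$. This vector contains only singlets of charge $\pm2$. ∎

## IV. The metallic phase in the N odd case

We use twist operators [5,9] built from

$$
q_x=\sum_\alpha k_\alpha\big(n_{\alpha x}-\tfrac12\big),\qquad\kappa=\sum_\alpha k_\alpha^2 .
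$$

For the Sp($2N$) model, take $k_\alpha=1$ for $\alpha>0$ and $k_\alpha=0$ otherwise, so that $\kappa=N$. In general, take $k_\alpha=\alpha+\frac12$, so that $\kappa=N(2N^2+1)/3$.

In both cases $q_x-S^z_x$ is a generator of the spin symmetry. Hence $[q_x,h_x]=0$ and $\sum_xq_x|0\rangle=0$. The operator $q_x$ is odd under the particle-hole map, and its spectrum lies in $\mathbb Z+N/2$.

**Theorem 2.** *Let $N$ be odd, let the interaction lie in the pairing region, and let $t>0$ be arbitrary.*

*(a) The charge gap satisfies $\Delta_c\le4\kappa t\sin(\pi/L)$.*

*(b) For every $\varepsilon>0$, the spectral weight of the local state $M_0|0\rangle$ at excitation energies at most $\varepsilon$ stays bounded away from zero as $L\to\infty$.*

*(c) $\sum_{x=1}^{L/2}x\,G_L(x)\to\infty$ as $L\to\infty$. In particular, no bound $G_L(x)\le Cx^{-\eta}$ with $\eta>2$ holds uniformly in $L$ for $x\le L/2$.*

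*Proof.* (a) Let $\mathcal U=\exp(2\pi i\sum_{x=1}^Lxq_x/L)$. Acting on $|0\rangle$, its translate by one site equals $e^{2\pi iq_1}\mathcal U=-\mathcal U$. So $\mathcal U|0\rangle$ is an even state orthogonal to $|0\rangle$.

The twist multiplies the hopping of component $\alpha$ by $e^{\pm2\pi ik_\alpha/L}$. Currents vanish in the real state $|0\rangle$. The kinetic energy of one component is at least its free value $-2t/\sin(\pi/L)$. Therefore

$$
\Delta\le\sum_\alpha\Big(1-\cos\frac{2\pi k_\alpha}L\Big)\frac{2t}{\sin(\pi/L)}\le4\kappa t\sin\frac\pi L .
$$

The trial state is neutral, and in an SP or CDW insulator it would only detect the second ground state. The Corollary converts the estimate into a bound on $\Delta_c$.

(b) For $L>2\ell+1$, consider the local twist

$$
\mathcal U_\ell=\exp\Big[i\pi\sum_{|x|\le\ell}(1+x/\ell)\,q_x\Big].\tag{14}
$$

The symmetry $q_x\to-q_{-x}$ multiplies it by $(-1)^{N(2\ell+1)}=-1$, so $\langle\mathcal U_\ell\rangle=0$. It modifies $2\ell$ bonds, so the mean excitation energy of $\mathcal U_\ell|0\rangle$ is at most $e_\ell=\pi^2\kappa t/\ell$. Jensen's inequality, Theorem 1 and the Schwarz inequality give

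$$
e^{-\tau e_\ell}\le\langle\mathcal U_\ell^\dagger e^{-\tau\hat H}\mathcal U_\ell\rangle\le a_\ell^{-1}\langle M_0e^{-\tau\hat H}M_0\rangle,
$$

where $a_\ell^{-1}=K(2\ell+1)^2$ is independent of $L$ and $\tau$.

Let $\nu$ be the weight of $M_0|0\rangle$ in $[0,2e_\ell]$. Since $\|M_0\|=N$,

$$
a_\ell e^{-\tau e_\ell}\le\nu+N^2e^{-2\tau e_\ell}.
$$

The choice $e^{-\tau e_\ell}=a_\ell/2N^2$ yields $\nu\ge a_\ell^2/4N^2$. It remains to take $\ell$ with $2e_\ell\le\varepsilon$.

(c) Suppose the sum is bounded along a subsequence. Let $\omega$ be a local limit of the corresponding ground states. By Theorem 1, $|\langle q_0q_x\rangle|\le K'G_L(x)$. Since the total $q$ vanishes, any interval $I$ satisfies

$$
\Big\langle\Big(\sum_{x\in I}q_x\Big)^2\Big\rangle=-\sum_{x\in I,\,y\notin I}\langle q_xq_y\rangle\le2K'\sum_{r=1}^{L/2}rG_L(r).\tag{15}
$$

In $\omega$, the commuting variables $q_x$ thus form a stationary process whose partial sums are bounded in mean square. The limiting pair correlation tends to zero at large distance. By Theorem 1, the process is therefore mixing.

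We conclude as in Aizenman, Goldstein and Lebowitz [18]. Let $\theta$ be the shift, and let $g$ be a weak limit point of the Cesàro means of the sums $q_0+\dots+q_n$. By the mean ergodic theorem, $q_0=g-\theta g$. Since $q_0\in\mathbb Z+\frac12$,

$$
\theta e^{2\pi ig}=-e^{2\pi ig}.
$$

A mixing shift has no eigenvalue $-1$, which is a contradiction. ∎

The threshold $\eta=2$ is optimal for the region as a whole. The region contains the free point, where the pair correlation decays as $x^{-2}$ at odd $x$.

## V. Absence of dimerization in Heisenberg chains

We now take the limit of Sec. II C. On any even ring, $H_S$ has a unique ground state [19]. So does the fermion model for large $|U|$, and Theorem 1 applies to it. Because $K$ does not depend on the couplings, (10) passes to the limit. It then holds for arbitrary spin operators $O,O'$, with

$$
M_x=(-1)^x(S^+_x+S^-_x),\qquad G_L(x)=(-1)^x\langle S^+_0S^-_x\rangle .
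$$

**Theorem 3.** *Consider (7) on even rings, with $S\ge1$ and $D\ge0$.*

*(a) The first excited level contains states with $S^z_{\rm tot}=\pm1$, which belong to a triplet if $D=0$.*

*(b) $G_L(x)\le C_S(\ln x)^{-1/2}$ for $2\le x\le L/2$. Every infinite-volume limit $\omega$ of the ground states is clustering for all local observables, and there is no dimer order:*

$$
\Big\langle\Big(\frac1L\sum_x(-1)^x\vec S_x\cdot\vec S_{x+1}\Big)^2\Big\rangle\to0 .
$$

*(c) For half-odd-integer $S$, the spin gap is at most $2\pi^2JS(S+1)/L$, and Theorem 2(b) holds. In every such $\omega$, the limit $G$ of $G_L$ satisfies $\sum_{x\ge1}xG(x)=\infty$.*

*Proof.* (a) The proof of the Corollary applies unchanged. At $D=0$ the state $M|0\rangle$ is a triplet.

(b) We use the infrared-bound route to Coleman's theorem [20]. Gaussian domination [21] states that the ground-state energy is not lowered by adding

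$$
-J\sum_xy_x(S^z_x+S^z_{x+1})+\frac J2\sum_xy_x^2,\qquad y_x\in\mathbb R .
$$

Its proof allows any uniform real on-site term, in particular $D(S^z_x)^2$.

Let $\sigma_k=L^{-1/2}\sum_xe^{ikx}S^z_x$ with $0<|k|\le\pi/2$. Expanding to second order in $y$, and using the $f$-sum rule, we obtain

$$
\langle\sigma_k^\dagger\hat H^{-1}\sigma_k\rangle\le\frac1{4J(1+\cos k)},\qquad\langle\sigma_k^\dagger\hat H\sigma_k\rangle\le JS(S+1)(1-\cos k).
$$

The Schwarz inequality gives, with $C$ depending only on $S$,

$$
\langle\sigma_k^\dagger\sigma_k\rangle\le C|k|.\tag{16}
$$

With sums restricted to $0<|k|\le\pi/2$, define

$$
f_y=\frac1L\sum_k\frac{\cos k(y-x)-\cos ky}{|k|},\qquad\Lambda=\frac1L\sum_k\frac{1-\cos kx}{|k|},\qquad\Xi=\sum_yf_yS^z_y .
$$

Then $f_x-f_0=2\Lambda$, and (16) gives $\langle\Xi^2\rangle\le2C\Lambda$. Hence

$$
2\Lambda\,G_L(x)=\big|\langle[\Xi,S^+_0S^-_x]\rangle\big|\le2\|S^+\|^2\sqrt{2C\Lambda}.
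$$

Keeping the terms with $|k|\ge2\pi/x$ and summing the cosines by parts gives $\Lambda\ge\pi^{-1}\ln x-{\rm const}$. This proves the bound on $G_L$.

By (10), all connected correlations of local operators obey a bound of the same form. This gives clustering. It also gives the absence of dimer order, because the disconnected part cancels in the staggered sum.

(c) The proofs of Theorem 2(a,b) apply with $q_x=S^z_x$, the transverse bond energy being at most $JS(S+1)$ in norm.

Suppose $\sum_xxG(x)<\infty$ in $\omega$. By (10), the longitudinal structure factor of $\omega$ is continuous. By (16) and $\sigma_0|0\rangle=0$, it vanishes at $k=0$. So (15) holds directly in $\omega$, and the proof of Theorem 2(c) gives a contradiction. ∎

For half-odd-integer spin, every thermodynamic limit of the periodic ground states is thus translation invariant and clustering, with an infinite correlation length. This is the gapless branch of the Affleck–Lieb alternative.

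## VI. The Haldane insulator in the N = 2 case

We use two external results, both resting on the computer-assisted estimates of Ref. [2].

**(P) Purity criterion [2].** Suppose that, for each $\beta$, the partition functions have the form $Z_L(\beta)=\sum_i|\lambda_i(\beta)|^L$ for all even $L\ge4$. Suppose also that, for some even $n\ge4$ and some $\beta$,

$$
Z_{2n}(\beta)/Z_n(\beta)^2\ge0.99,\qquad Z_{2n}(2\beta)/Z_{2n}(\beta)^2\ge0.99 .\tag{17}
$$

Then for all even $L\ge n$ the ground state is unique, with gap larger than $(\ln20)/\beta$. For the spin-1 Heisenberg chain, both ratios are at least $0.9995$ at $n=4608$, $\beta J=1568$.

**(T) Topological index [2,3].** The ground states of even spin-1 Heisenberg rings converge to a state $\omega$ with $\lim_{\ell\to\infty}\omega(\mathcal U_\ell)=-1$, where $q_x=S^z_x$ in (14).

**Theorem 4.** *Let $N=2$ and $J=2t^2/5|U|$. There are $u_0,\delta>0$ such that, for $U\le-u_0t$ and $|2U-V|\le\delta J$, the gap to all excitations exceeds $J\ln20/1568$ for $L\ge4608$. Moreover, $\langle\mathcal U_\ell\rangle\to-1$ when first $L$ and then $\ell$ tend to infinity.*

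*Proof.* We adapt the bond expansion of Ref. [2]; fermionic versions of (P) are also discussed by Grover [4]. For every even $L$, give the closing bond the sign $(-1)^{L/2+1}$. This is the periodic ring when $L\equiv2\pmod4$.

Let $f_\alpha$, $\Pi$ and $C_\alpha=\Pi f_\alpha$ now be single-site matrices. After a Jordan–Wigner transformation, each bond of $-H_t$ is $t\sum_\alpha(C_\alpha^T\otimes f_\alpha+C_\alpha\otimes f_\alpha^T)$. The closing bond has the extra factor $(-1)^{L/2}\Pi_{\rm tot}$.

On even sites, apply the unitary map $f\to C^T$. It preserves $h$ and $\Pi$, and sends $C\to-f^T$. The odd and even bonds become, respectively,

$$
t\sum_\alpha(C_\alpha\otimes C_\alpha+C_\alpha^T\otimes C_\alpha^T),\qquad-t\sum_\alpha(f_\alpha\otimes f_\alpha+f_\alpha^T\otimes f_\alpha^T).
$$

Expand $Z_L$ in the Dyson series in $t$. Each bond carries a history $\xi$, a finite list of times and operator labels. Weighting each event by $t\,d\tau$ defines a finite measure on histories. A term vanishes unless the numbers of events on all bonds have the same parity $p$. The signs then combine into

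$$
(-1)^{pL/2}\big[(-1)^{L/2}\Pi_{\rm tot}\big]^p=\prod_x\Pi_x^p .
$$

Every site therefore contributes the same bounded real kernel $k_p(\xi,\xi')$. It is the trace of $\Pi^pe^{-\beta h}$ with time-ordered insertions from the odd bond $\xi$ and the even bond $\xi'$ at that site. Thus

$$
Z_L=\sum_{p=0,1}{\rm Tr}\,(k_pk_p^T)^{L/2}.
$$

This is the form required in (P), with $\lambda_i$ the singular values of the Hilbert–Schmidt operators $k_p$.

The ratios (17) involve only two lengths and are insensitive to energy shifts proportional to $L$. By Sec. II C, they tend to their Heisenberg values as $(t/|U|,D/J)\to(0,0)$. So (17) holds for suitable $u_0$ and $\delta$, which proves the gap.

For the index, write $H=H_0+D\sum_x(S^z_x)^2+H_t$ up to a constant, with $H_0=2U\sum_x(\vec S_x^{\,2}-2)\ge0$. On a single bond, the hopping has no matrix element within the kernel of $H_0$, and the other levels are of order $|U|$. Hence $H_0+2H_t\ge-CJL$. The product state with $S=1$, $S^z=0$ on each site shows that $E_0\le0$. Together these give $-\langle H_t\rangle\le(C+\delta)JL$.

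The twist (14) therefore costs an energy $O(J/\ell)$, uniformly in the couplings. Its expectation is real by particle-hole symmetry, and the gap gives

$$
\langle\mathcal U_\ell\rangle^2\ge1-C'/\ell .
$$

For $\ell>C'$ and fixed $L$, the expectation is continuous and nonzero on the connected parameter region. Its sign is thus that of the Heisenberg limit, which by (T) is negative for large $\ell$ and $L$. ∎

In the rung-singlet product state ($t=0$, $D>0$) one has $\langle\mathcal U_\ell\rangle=+1$. The twist index [3] therefore identifies the phase of Theorem 4 as the HI.

## VII. Conclusion

Throughout the regions (3) and (4), singlet pairing bounds every competing correlation, and the lowest even excitation is a singlet pair. For odd $N$, this turns the LSM constraint into a proof that the charge gap closes and that pair correlations are not short-ranged, at any interaction strength and without Sp($2N$) fine-tuning. The same inequality excludes dimer order in Heisenberg rings of any spin $S\ge1$. Together with Theorem 4, it shows that on the SU(2)$_c$ line at strong attraction, $N=2$ is a topological insulator while every odd $N$ is gapless.

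Several predictions of Ref. [8] are not proved here:

- For odd $N$, we have not obtained the Sp($2N$) spin gap, the central charge $c=1$ or the Luttinger exponents.
- We exclude true long-range pair order, and any crystalline order coexisting with it, only in the limit (7).
- The Haldane gap remains open for even $N\ge4$, and for $N=2$ at weak coupling.

The constant $K$ comes from a compactness argument. An estimate of its growth with $|A|$ and $|B|$ would make Theorem 2(b) quantitative.
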